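\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\newtheorem*{THMD}{Theorem D}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\newtheorem{q}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{remark}
\newtheorem*{note}{Note}

\def\s{\subseteq}
\def\br{\blacktriangleright}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\meet}{meet}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\stick}{stick}

\begin{document}
\title[Square, a Cohen real, and Souslin trees]{Square, a single Cohen real, and homogeneous Souslin trees}
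\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\square_{\aleph_1}$ holds, then after adding a single Cohen real there exists a uniformly coherent (hence homogeneous) $\aleph_2$-Souslin tree, whatever the cardinal arithmetic may be.

No forcing is needed if $2^{\aleph_0}\le\aleph_2$, or if some nonmeager set of reals has size at most $\aleph_2$, or if $\mathfrak b_{\aleph_1}=\aleph_2$. In each of these cases, the $\aleph_2$-Souslin hypothesis therefore implies that $\aleph_2$ is Mahlo in $L$.

The construction works at all double successors. For instance, for every infinite cardinal $\mu$, the conjunction of $\square_{\mu^+}$ and $2^\mu\le\mu^{++}$ yields a uniformly coherent $\mu^{++}$-Souslin tree.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection*{Background and results}
Jensen's construction \cite{jensen} of a $\lambda^+$-Souslin tree has two ingredients. A $\square_\lambda$-sequence carries the recursion through the limit levels, and a diamond sequence anticipates the antichains. By work of Gregory \cite{gregory} and Shelah \cite{diamonds}, for uncountable $\lambda$ the second ingredient may be traded for $2^\lambda=\lambda^+$.

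Homogeneous trees have required more effort. Veli\v{c}kovi\'c \cite{velickovic} built a strongly homogeneous $\aleph_2$-Souslin tree from a square with a built-in diamond. Rinot \cite{ost} introduced the Ostaszewski square, derived it from $\square_\lambda$ and fragments of \textsf{GCH}, and used it to build a homogeneous $\lambda^+$-Souslin tree for singular $\lambda$. He then asked whether the fragments of \textsf{GCH} are needed for his principle. The present paper addresses the corresponding question for the trees themselves: how much must be added to square in order to get a homogeneous Souslin tree?

Here is what the literature offers at $\aleph_2$, even if homogeneity is not required. An $\aleph_2$-Souslin tree exists under each of the following hypotheses:
\begin{itemize}
\item \textsf{CH} and an $(\aleph_1,1)$-morass (Shelah and Stanley \cite{shst});
\item $\diamondsuit(\aleph_1)$ and $\square_{\aleph_1}$ (Lambie-Hanson and Rinot \cite{lhr}, who report an earlier unpublished construction of Foreman);
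\item $\mathfrak b=\aleph_1$, $2^{\aleph_1}=\aleph_2$ and $\square(\aleph_2)$ (Rinot \cite{jkappa}, improving on \cite{revisited}).
\end{itemize}
Each of these, like Jensen's hypothesis, entails an instance of \textsf{GCH}.

Souslin trees may also arise as a by-product of forcing. Shelah \cite{solovay} proved that one Cohen real adds an $\aleph_1$-Souslin tree. Irrgang \cite{irrgang} used a morass to design a ccc poset of size $\aleph_1$ that adds an $\aleph_2$-Souslin tree. Our first result is that, given square, a \emph{countable} poset is enough, and the tree may be taken to be uniformly coherent, which is a strong form of homogeneity.

\begin{THMA} Suppose that $\square_{\aleph_1}$ holds. Then in the extension by a single Cohen real, there exists a uniformly coherent $\aleph_2$-Souslin tree.
\end{THMA}
\begin{note} Rinot \cite[Question 6.1]{jkappa} asked whether $\square(\aleph_2)$ implies that there is an $\aleph_2$-Souslin tree after adding one Cohen real. Theorem A gives a positive answer under the stronger principle $\square_{\aleph_1}$. It does not settle the question as asked.
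\end{note}

The Cohen real is used only for bounding a certain cardinal characteristic, and there are several other ways to bound it.

\begin{THMB} Suppose that $\square_{\aleph_1}$ holds. Then each of the following entails the existence of a uniformly coherent $\aleph_2$-Souslin tree:
\begin{itemize}
\item $2^{\aleph_0}\le\aleph_2$;
\item more generally, $\non(\mathcal M)\le\aleph_2$ or $\stick\le\aleph_2$;
\item $\mathfrak b_{\aleph_1}=\aleph_2$.
\end{itemize}
\end{THMB}

By Jensen's work \cite{jensen}, if $\square_{\aleph_1}$ fails, then $\aleph_2$ is Mahlo in $L$. This gives a lower bound for the $\aleph_2$-Souslin hypothesis that involves no instance of \textsf{GCH}.

\begin{cor}\label{mahlo} Suppose that there are no homogeneous $\aleph_2$-Souslin trees. If $2^{\aleph_0}\le\aleph_2$, or $\mathfrak b_{\aleph_1}=\aleph_2$, or the universe is an extension of some ground model by a single Cohen real, then $\aleph_2$ is Mahlo in $L$.
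\end{cor}

Higher up, it is proved in \cite{lhr} that for uncountable $\mu$, a $\mu^{++}$-Souslin tree may be obtained from $\square_{\mu^+}$ and $2^\mu=\mu^+$. That proof goes through $\diamondsuit(\mu^+)$. The next theorem applies also when $\diamondsuit(\mu^+)$ and $\diamondsuit(\mu^{++})$ both fail.

\begin{THMC} Suppose that $\square_{\mu^+}$ holds for an infinite cardinal $\mu$. Then there exists a uniformly coherent $\mu^{++}$-Souslin tree, provided that either:
\begin{itemize}
\item $2^\mu\le\mu^{++}$; or
\item $\mu$ is regular and $\mathfrak b_{\mu^+}=\mu^{++}$.
\end{itemize}
If $\mu^{<\mu}=\mu$, then such a tree also exists after adding one Cohen subset of $\mu$.
\end{THMC}

We now introduce the characteristic behind all three theorems. Say that two functions \emph{meet} if they take the same value at some common point of their domains.

\begin{defn} For an infinite cardinal $\mu$, let $\meet(\mu)$ be the least size of a family $\mathcal G\s{}^{<\mu^+}\mu^+$ with the following property: for every sequence $\langle h_j\mid j<\mu\rangle$ of functions from $\mu^+$ to $\mu^+$, there is a single $g\in\mathcal G$ that meets $h_j$ for all $j<\mu$.
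\end{defn}

The main result of the paper is:

\begin{THMD} Suppose that $\square_{\mu^+}$ holds for an infinite cardinal $\mu$, and $\meet(\mu)\le\mu^{++}$. Then there exists a uniformly coherent $\mu^{++}$-Souslin tree.
\end{THMD}

The proof seals no antichains. We build $\mu^+$ many coherent trees at once, and show that they cannot all have large antichains. Along with the trees we build $\mu^+$ many paths. Each path picks a node from every level of every tree, and is a branch modulo a filter of its own. The paths make detours through guessed nodes. If every tree had a large antichain, then some path would visit $\mu^+$ many members of these antichains while using only $\mu$ many genuine chains, which is absurd.

Let us record where the ingredients come from. The strategy of showing, by a pigeonhole argument, that one tree out of many is Souslin is the one behind the super-Souslin trees of \cite{shst}; see also \cite{lhr}. The paths are relatives of ascent paths. The matrix of Lemma \ref{matrix} is a form of Todor\v{c}evi\'c's function $\rho$ \cite[Chapter 7]{walks}. Trying out at $\gamma$ a small set of candidates that were enumerated before $\gamma$ is a device from the proofs of diamond in \cite{gregory} and \cite{diamonds}, and it is used in \cite{ost} as well.

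\subsection*{Organization of this paper}
Section \ref{sec2} gives upper bounds for $\meet(\mu)$. Section \ref{sec3} prepares two combinatorial tools, and Section \ref{sec4} contains the construction of the tree. Theorems A--D are derived in Section \ref{sec5}. In Section \ref{sec6}, we discuss the limits of the method and list some questions.

\subsection*{Notation and Conventions}
Throughout, $\mu$ is an infinite cardinal, and
$$\lambda:=\mu^+,\qquad \kappa:=\mu^{++}.$$
We write $E^\kappa_\theta:=\{\alpha<\kappa\mid\cf(\alpha)=\theta\}$, and for a set of ordinals $C$, $\acc(C):=\{\alpha\in C\mid\sup(C\cap\alpha)=\alpha>0\}$. A \emph{$\square_\lambda$-sequence} is a sequence $\langle C_\beta\mid\beta<\kappa\rangle$ such that for every limit $\beta$, $C_\beta$ is a club in $\beta$ of order-type $\le\lambda$, and $C_\alpha=C_\beta\cap\alpha$ for all $\alpha\in\acc(C_\beta)$. For other $\beta$, we take $C_\beta=\emptyset$.

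The least size of a nonmeager set of reals is $\non(\mathcal M)$. We write $\stick$ for the least size of a family of countably infinite subsets of $\omega_1$ such that every uncountable subset of $\omega_1$ includes one of them. We write $\mathfrak b_\lambda$ for the least size of a family $\mathcal F\s{}^\lambda\lambda$ such that for every $h\in{}^\lambda\lambda$, some $f\in\mathcal F$ satisfies $h(x)\le f(x)$ for cofinally many $x<\lambda$. Recall that $\mathfrak b_\lambda>\lambda$.

The symmetric difference of sets $a$ and $b$ is denoted by $a\oplus b$. A sequence $\vec t=\langle t_\alpha\mid\alpha<\kappa\rangle$ with $t_\alpha\s\alpha$ is \emph{coherent} if $t_\alpha\oplus(t_\beta\cap\alpha)$ is finite whenever $\alpha<\beta<\kappa$. It induces the tree
$$T(\vec t\,):=\{(\alpha,t_\alpha\oplus s)\mid\alpha<\kappa,\ s\in[\alpha]^{<\omega}\},$$
where $(\alpha,a)\le(\beta,b)$ iff $\alpha\le\beta$ and $a=b\cap\alpha$. A tree of this form is called \emph{uniformly coherent}. Its height is $\kappa$, and its levels have size $\le\lambda$. It is homogeneous: given nodes $(\alpha,a)$ and $(\alpha,a')$, the map $(\beta,b)\mapsto(\beta,(b\oplus a\oplus a')\cap\beta)$ is an automorphism that exchanges them. As every node has two immediate successors, a chain of size $\kappa$ gives rise to an antichain of size $\kappa$. So $T(\vec t\,)$ is $\kappa$-Souslin iff it has no antichain of size $\kappa$.

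\section{Meeting many functions at once}\label{sec2}

\begin{prop}\label{easy}
\begin{enumerate}
\item $\meet(\mu)\le2^\mu$.
\item $\meet(\aleph_0)\le\non(\mathcal M)$.
\item If $\stick\le\aleph_2$, then $\meet(\aleph_0)\le\aleph_2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The family ${}^\mu\lambda$ has size $2^\mu$, and it contains the function $j\mapsto h_j(j)$.

(2) For every infinite $\delta<\omega_1$, view ${}^\delta\delta$ as a copy of the Baire space, and fix a nonmeager $\mathcal G_\delta\s{}^\delta\delta$ of size $\non(\mathcal M)$. Given $\langle h_j\mid j<\omega\rangle$, pick an infinite $\delta<\omega_1$ closed under all the $h_j$. For each $j$, the members of ${}^\delta\delta$ that meet $h_j$ form a dense open set. So some $g\in\mathcal G_\delta$ meets every $h_j$.

(3) Apply the hypothesis to $\omega_1\times\omega_1$. This gives a family $\mathcal X$ of at most $\aleph_2$ many countably infinite partial functions from $\omega_1$ to $\omega_1$, such that every $h:\omega_1\to\omega_1$ extends one of them. Since $\cf([\omega_2]^{\le\omega},\s)=\aleph_2$, there is a cofinal $\mathcal Y\s[\mathcal X]^{\le\omega}$ of size $\le\aleph_2$. For $Y\in\mathcal Y$, pick pairwise distinct points $x_f\in\dom(f)$, for $f\in Y$, and then $g_Y\in{}^{<\omega_1}\omega_1$ with $g_Y(x_f)=f(x_f)$ for all $f\in Y$. The family $\{g_Y\mid Y\in\mathcal Y\}$ is as required.
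\end{proof}

The next bound relies on the following theorem of \textsf{ZFC}. The case $\mu=\aleph_0$ is due to Moore \cite{moore}. For the history of the other cases and a uniform proof, see Rinot and Todor\v{c}evi\'c \cite{rt}.

\begin{fact}\label{rect} If $\mu$ is regular, then there is a coloring $d:[\lambda]^2\to\mu$ such that for all cofinal $A,B\s\lambda$ and all $v<\mu$, there are $\xi\in A$ and $x\in B$ with $\xi<x$ and $d(\xi,x)=v$.
\end{fact}

\begin{prop}\label{bound} If $\mu$ is regular, then $\meet(\mu)\le\mathfrak b_\lambda$.
\end{prop}
\begin{proof} Let $d$ be as in Fact \ref{rect}, and let $\mathcal F$ witness the value of $\mathfrak b_\lambda$. For $\epsilon<\lambda$, fix a surjection $e_\epsilon:\mu\to\epsilon+1$. For $f\in\mathcal F$ and $\xi<\lambda$, define $g_{f,\xi}:\lambda\to\lambda$ by
$$g_{f,\xi}(x):=\begin{cases}e_{f(x)}(d(\xi,x)),&x>\xi;\\0,&\text{otherwise}.\end{cases}$$
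Let $\mathcal G$ consist of the proper initial segments of these functions. Then $|\mathcal G|\le\mathfrak b_\lambda$.

Given $\langle h_j\mid j<\mu\rangle$, pick $f\in\mathcal F$ such that $\sup_{j<\mu}h_j(x)\le f(x)$ for cofinally many $x$. For each $j<\mu$, there is then some $v_j<\mu$ for which $B_j:=\{x<\lambda\mid h_j(x)=e_{f(x)}(v_j)\}$ is cofinal. By the choice of $d$, the set
$$A_j:=\{\xi<\lambda\mid d(\xi,x)\ne v_j\text{ for all }x\in B_j\text{ above }\xi\}$$
is bounded in $\lambda$. Pick $\xi\in\lambda\setminus\bigcup_{j<\mu}A_j$. Then $g_{f,\xi}$ meets every $h_j$, and hence so does one of its proper initial segments.
\end{proof}

\begin{prop}\label{cohen} If $\mu^{<\mu}=\mu$, then $\meet(\mu)\le\lambda$ in the extension by one Cohen subset of $\mu$.
\end{prop}
\begin{proof} We force with $\mathbb P:={}^{<\mu}\mu$, which has size $\mu$ and preserves cardinals. Let $r:\mu\to\mu$ be the generic function. In the ground model, fix a bijection $e_\delta:\mu\to\delta$ for each $\delta\in[\mu,\lambda)$. We show that the functions $g_\delta:=e_\delta\circ r\circ e_\delta^{-1}$ form a witness.

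Let $\langle\dot h_j\mid j<\mu\rangle$ be names for functions from $\lambda$ to $\lambda$. Since $|\mathbb P|<\lambda$, for all $j<\mu$ and $p\in\mathbb P$ there are an extension $p_j$ of $p$ and a set $X_{j,p}\in[\lambda]^\mu$ such that $p_j$ decides $\dot h_j(x)$ for all $x\in X_{j,p}$. Pick $\delta\in[\mu,\lambda)$ above all of the sets $X_{j,p}$ and above all of the values so decided.

Now let $j$ and $p$ be arbitrary. Pick $x\in X_{j,p}$ with $e_\delta^{-1}(x)\notin\dom(p_j)$, and let $v$ be the value that $p_j$ assigns to $\dot h_j(x)$. Extend $p_j$ to a condition that maps $e_\delta^{-1}(x)$ to $e_\delta^{-1}(v)$. This condition forces that $g_\delta(x)=\dot h_j(x)$. By density, $g_\delta$ meets every $h_j$.
\end{proof}

\section{A matrix, and a sequence of filters}\label{sec3}

Assume $\square_\lambda$. We may fix a $\square_\lambda$-sequence $\langle C_\beta\mid\beta<\kappa\rangle$ and a stationary $S\s E^\kappa_\omega$ such that
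$$S\cap\acc(C_\beta)=\emptyset\quad\text{for all }\beta<\kappa.$$
This is standard. Start with any $\square_\lambda$-sequence, and find $\theta<\lambda$ for which $S:=\{\gamma\in E^\kappa_\omega\mid\otp(C_\gamma)=\theta\}$ is stationary. Then delete the first $\theta+1$ elements of every $C_\beta$ whose order-type exceeds $\theta$.

Our recursions will distinguish three types of nonzero ordinals $\beta<\kappa$:
\begin{itemize}
\item \emph{Type I}: $\beta$ is a successor.
\item \emph{Type II}: $\acc(C_\beta)$ is cofinal in $\beta$.
\item \emph{Type III}: all others.
\end{itemize}
If $\beta$ is of type III, then $\cf(\beta)=\omega$ and $\otp(C_\beta)<\lambda$. In this case, we fix an increasing sequence $\langle\beta_n\mid n<\omega\rangle$, cofinal in $\beta$, where $\beta_0$ is the largest element of $\acc(C_\beta)$ if this set is nonempty, and $\beta_0=0$ otherwise. Note that $\acc(C_\beta)\s\acc(C_{\beta_0})\cup\{\beta_0\}$.

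\begin{lemma}\label{matrix} There is a matrix $\langle D_\xi(\beta)\mid\xi<\lambda,\beta<\kappa\rangle$ such that for all $\beta<\kappa$:
\begin{enumerate}
\item $\langle D_\xi(\beta)\mid\xi<\lambda\rangle$ is a $\s$-increasing sequence of sets of size $\le\mu$ whose union is $\beta$;
\item if $\xi<\lambda$ and $\alpha\in D_\xi(\beta)\cup\acc(C_\beta)$, then $D_\xi(\alpha)=D_\xi(\beta)\cap\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof} We use recursion on $\beta$, starting with $D_\xi(0):=\emptyset$.

$\br$ If $\beta=\alpha+1$, let $D_\xi(\beta):=D_\xi(\alpha)\cup\{\alpha\}$. Both clauses are clear.

$\br$ If $\beta$ is of type II, put $Z_\xi:=\acc(C_\beta)$ for all $\xi<\lambda$.

$\br$ If $\beta$ is of type III, pick ordinals $0=\xi_0<\xi_1<\cdots$ below $\lambda$ such that $\xi_1>\otp(C_\beta)$, and $\beta_n\in D_{\xi_{n+1}}(\beta_{n+1})$ for all $n<\omega$. Put $Z_\xi:=\{\beta_n\mid\xi_n\le\xi\}$.

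In the last two cases, let $D_\xi(\beta):=\bigcup_{\alpha\in Z_\xi}D_\xi(\alpha)$. By the induction hypothesis, $D_\xi(\alpha')=D_\xi(\alpha)\cap\alpha'$ for all $\alpha'<\alpha$ in $Z_\xi$. Hence $D_\xi(\beta)\cap\alpha=D_\xi(\alpha)$ for all $\alpha\in Z_\xi$. Every member of $D_\xi(\beta)\cup\acc(C_\beta)$ lies in $\{\alpha\}\cup D_\xi(\alpha)\cup\acc(C_\alpha)$ for some $\alpha\in Z_\xi$, so (2) follows.

In (1), the only point that needs an argument is that $|D_\xi(\beta)|\le\mu$ when $\otp(C_\beta)=\lambda$. Pick $\alpha\in\acc(C_\beta)$ with $\otp(C_\alpha)\ge\xi$. We show by induction that $D_\xi(\alpha')=D_\xi(\alpha)$ for all $\alpha'\in\acc(C_\beta)\setminus\alpha$. At limit points of $\acc(C_\beta)$, we took unions. Any other $\alpha'>\alpha$ is of type III and has $\otp(C_{\alpha'})>\xi$, so that $D_\xi(\alpha')=D_\xi(\alpha'')$, where $\alpha''$ is the predecessor of $\alpha'$ in $\acc(C_\beta)$. Thus $D_\xi(\beta)=D_\xi(\alpha)$.
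\end{proof}

The second tool needs no hypothesis. It provides $\mu^+$ many filters on a set of size $\mu$, such that any initial segment of them can be separated from each other and from the rest.

\begin{lemma}\label{filters} There are a set $J$ of size $\le\mu$, proper filters $\langle F_c\mid c<\lambda\rangle$ on $J$, and functions $m:J\to\omega$ and $\pi_\nu:J\to\nu+1$, for $\nu<\lambda$, such that for all $c,\nu<\lambda$ and $n<\omega$:
\begin{enumerate}
\item $\{j\in J\mid\pi_\nu(j)=\min\{c,\nu\}\}\in F_c$;
\item $\{j\in J\mid m(j)\ge n\}\in F_c$.
\end{enumerate}
\end{lemma}
\begin{proof} By the Hewitt--Marczewski--Pondiczery theorem \cite[2.3.15]{engelking}, a product of at most $2^\mu$ many discrete spaces, each of size $\le\mu$, has a dense subset of size $\le\mu$. Let $J$ be such a subset of $\omega\times\prod_{\nu<\lambda}(\nu+1)$, and let $m$ and the $\pi_\nu$ be the coordinate maps. For a fixed $c$, any finite intersection of sets listed in (1) and (2) is the trace on $J$ of a nonempty open set. So these sets generate a proper filter $F_c$.
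\end{proof}

\section{A homogeneous Souslin tree}\label{sec4}

\begin{thm}\label{main} If $\square_\lambda$ holds and $\meet(\mu)\le\kappa$, then there exists a uniformly coherent $\kappa$-Souslin tree.
\end{thm}
\begin{proof} We keep all of the objects of Section \ref{sec3}, and fix a few more.

\smallskip
\underline{Candidates.} Put $N:=\kappa\times[\kappa]^{<\omega}$. We think of $(\alpha,s)\in N$ as a name for the node $(\alpha,t_\alpha\oplus s)$. Fix a list $\langle q_\zeta\mid\zeta<\kappa\rangle$ of members of ${}^{<\lambda}N$ such that any $\mu$ many functions from $\lambda$ to $N$ are all met by a single $q_\zeta$. To get such a list, note that any $\mu$ many such functions have their ranges inside a single set $\epsilon\times[\epsilon]^{<\omega}$ with $\lambda\le\epsilon<\kappa$. So it suffices to compose the members of a witness to $\meet(\mu)\le\kappa$ with one bijection from $\lambda$ to $\epsilon\times[\epsilon]^{<\omega}$ for each such $\epsilon$.

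\smallskip
\underline{Ladders.} For $\gamma\in S$, fix an increasing sequence $\langle\gamma[n]\mid n<\omega\rangle$, cofinal in $\gamma$, with $\gamma[0]=0$.

\smallskip
\underline{Colors.} Fix a bijection $c\mapsto(\xi_c,o_c)$ from $\lambda$ to $\lambda\times\lambda$. Say that $\gamma<\kappa$ \emph{has color $c$} if $\otp(D_{\xi_c}(\gamma))=o_c$. So each $\gamma$ has $\lambda$ many colors, one for each value of $\xi_c$. By Lemma \ref{matrix}(2), for all $\beta$ and $c$, at most one element of $D_{\xi_c}(\beta)\cup\{\beta\}$ has color $c$.

\smallskip
\underline{Arrays.} Our trees will be indexed by $I:=J\times\mu\times\lambda$. For $j\in J$, put $I_j:=\{j\}\times\mu\times\lambda$. An \emph{array} is a family $a=\langle a^i\mid i\in I\rangle$ of subsets of $\kappa$. Operations on arrays, such as $a\oplus b$ and $a\cap\alpha$, are performed coordinatewise, and $\mathbf 0$ is the array of empty sets. For $c<\lambda$, write
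$$a=_cb\quad\text{iff}\quad\{j\in J\mid a^i=b^i\text{ for all }i\in I_j\}\in F_c.$$
This is an equivalence relation, and it respects finite coordinatewise operations.

\smallskip
By recursion on $\beta<\kappa$, we shall construct an array $t_\beta$ of subsets of $\beta$. If $\beta\in S$, then right after defining $t_\beta$ we shall define, for each color $c$ of $\beta$, an array $w_{\beta,c}$ of finite subsets of $\beta$. These are the detours. From them we derive, for all $\beta<\kappa$ and $c<\lambda$:
\begin{align*}
u^-_{\beta,c}&:=\begin{cases}w_{\gamma,c},&\text{if }\gamma\in S\cap D_{\xi_c}(\beta)\text{ has color }c;\\ \mathbf 0,&\text{if there is no such }\gamma;\end{cases}\\
u_{\beta,c}&:=\begin{cases}w_{\gamma,c},&\text{if }\gamma\in S\cap(D_{\xi_c}(\beta)\cup\{\beta\})\text{ has color }c;\\ \mathbf 0,&\text{if there is no such }\gamma.\end{cases}
\end{align*}
Note that $u^-_{\beta,c}$ is available before stage $\beta$. We shall maintain the following, for all $\alpha<\beta$ and $c<\lambda$:
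\begin{enumerate}
\item[(i)] $t^i_\alpha\oplus(t^i_\beta\cap\alpha)$ is finite for every $i\in I$;
\item[(ii)] if $\alpha\in\acc(C_\beta)$, then $t_\beta\cap\alpha=t_\alpha$;
\item[(iii)] if $\alpha\in D_{\xi_c}(\beta)$, then $t_\beta\cap\alpha=_ct_\alpha$;
\item[(iv)] if $\beta\in S$ has color $c$, then $w_{\beta,c}\cap\alpha=_c\mathbf 0$;
\item[(v)] $(t_\beta\oplus u_{\beta,c})\cap\alpha=_ct_\alpha\oplus u_{\alpha,c}$.
\end{enumerate}
Clause (v) says that $\langle t_\beta\oplus u_{\beta,c}\mid\beta<\kappa\rangle$ is a branch modulo $F_c$. These are the paths mentioned in the introduction.

\smallskip
\underline{Defining $t_\beta$.} Let $t_0:=\mathbf 0$. Suppose that $\beta>0$, and that the construction has been carried out below $\beta$. Call $c<\lambda$ \emph{exceptional for $\alpha<\beta$} if
$$u^-_{\beta,c}\cap\alpha\ne_cu_{\alpha,c}.$$

\begin{claim}\label{exc} Let $\alpha<\beta$.
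\begin{enumerate}
\item If $\alpha\in D_{\xi_c}(\beta)\cup\acc(C_\beta)$, then $c$ is not exceptional for $\alpha$.
\item At most $\mu$ many colors are exceptional for $\alpha$.
\end{enumerate}
\end{claim}
\begin{proof} (1) By Lemma \ref{matrix}(2), and since $S\cap\acc(C_\beta)=\emptyset$, we have
$$S\cap D_{\xi_c}(\beta)\cap(\alpha+1)=S\cap(D_{\xi_c}(\alpha)\cup\{\alpha\}).$$
If this set has an element $\gamma$ of color $c$, then $u^-_{\beta,c}\cap\alpha=w_{\gamma,c}=u_{\alpha,c}$. Otherwise $u_{\alpha,c}=\mathbf 0$, while $u^-_{\beta,c}$ is either $\mathbf 0$ or $w_{\gamma,c}$ for some $\gamma\in(\alpha,\beta)$. In the latter case, apply (iv) at $\gamma$.

(2) Pick $\xi<\lambda$ with $\alpha\in D_\xi(\beta)$, and suppose that $c$ is exceptional for $\alpha$. By (1), $\xi_c<\xi$. One of $u^-_{\beta,c}$ and $u_{\alpha,c}$ differs from $\mathbf 0$, so that $o_c\le\max\{\otp(D_\xi(\alpha)),\otp(D_\xi(\beta))\}<\lambda$. There are at most $\mu$ many such pairs $(\xi_c,o_c)$.
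\end{proof}

For each $\alpha<\beta$, we now modify $t_\alpha$ so as to suit all colors at once. Pick $\nu<\lambda$ above all the colors that are exceptional for $\alpha$. For $j\in J$ and $i\in I_j$, put
$$z^i_\alpha:=\begin{cases}t^i_\alpha\oplus u^i_{\alpha,c}\oplus\big((u^-_{\beta,c})^i\cap\alpha\big),&\text{if }c:=\pi_\nu(j)\text{ is smaller than }\nu;\\ t^i_\alpha,&\text{if }\pi_\nu(j)=\nu.\end{cases}$$
Then $z^i_\alpha\oplus t^i_\alpha$ is a finite subset of $\alpha$ for every $i$. Moreover,
\begin{equation}\label{z}
z_\alpha=_ct_\alpha\oplus u_{\alpha,c}\oplus(u^-_{\beta,c}\cap\alpha)\quad\text{for every }c<\lambda.
\end{equation}
Indeed, if $c<\nu$, then $\pi_\nu(j)=c$ for $F_c$-almost all $j$. If $c\ge\nu$, then $\pi_\nu(j)=\nu$ for $F_c$-almost all $j$, and $c$ is not exceptional, so that both sides are $=_ct_\alpha$.

Combining \eqref{z} with clause (v) below $\beta$, and with Claim \ref{exc}(1), we get for every $c<\lambda$:
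\begin{align}
z_\alpha\cap\alpha'&=_cz_{\alpha'}&&\text{whenever }\alpha'<\alpha<\beta;\label{zz}\\
z_\alpha&=_ct_\alpha&&\text{whenever }\alpha\in D_{\xi_c}(\beta)\cup\acc(C_\beta)\cup\{0\}.\label{zt}
\end{align}
We shall define $t_\beta$ so that (i) and (ii) hold, and
\begin{equation}\label{goal}
t_\beta\cap\alpha=_cz_\alpha\quad\text{for all }\alpha<\beta\text{ and }c<\lambda.
\end{equation}
By \eqref{zz}, it suffices to check \eqref{goal} for a cofinal set of $\alpha<\beta$. The same goes for (i).

$\br$ If $\beta=\alpha+1$, let $t_\beta:=z_\alpha$.

$\br$ If $\beta$ is of type II, let $t_\beta:=\bigcup_{\alpha\in\acc(C_\beta)}t_\alpha$. By (ii) below $\beta$, we have $t_\beta\cap\alpha=t_\alpha$ for all $\alpha\in\acc(C_\beta)$. This gives (i) and (ii), and with \eqref{zt} it gives \eqref{goal}.

$\br$ If $\beta$ is of type III, let
$$t_\beta:=t_{\beta_0}\cup\bigcup_{n<\omega}(z_{\beta_{n+1}}\setminus\beta_n).$$
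Clause (ii) holds because $t_\beta\cap\beta_0=t_{\beta_0}$. For each $n$, the array $t_\beta\cap\beta_n$ consists of finitely many pieces. In every coordinate, each piece differs finitely from the corresponding part of $t_{\beta_n}$, which gives (i). By \eqref{zz} and \eqref{zt}, each piece is $=_c$ to the corresponding part of $z_{\beta_n}$, which gives \eqref{goal}.

In all three cases, (iii) follows from \eqref{zt} and \eqref{goal}.

\smallskip
\underline{Defining the detours.} Suppose that $\beta\in S$ has color $c$. If $\beta[n]\notin D_{\xi_c}(\beta)$ for some $n$, let $w_{\beta,c}:=\mathbf 0$.

Otherwise, fix a surjection $e_{\beta,c}:\mu\to D_{\xi_c}(\beta)$. For $j\in J$, let $\eta_{\beta,c}(j)$ be the largest $\eta\in\{\beta[n]\mid n\le m(j)\}$ such that
\begin{equation}\label{eta}
t^i_\beta\cap\eta=t^i_\eta\quad\text{for all }i\in I_j.
\end{equation}
This makes sense, since $\eta=0$ qualifies. By (iii) and Lemma \ref{filters}(2), for each $n$ we have $\eta_{\beta,c}(j)\ge\beta[n]$ for $F_c$-almost all $j$. That is,
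\begin{equation}\label{high}
\{j\in J\mid\eta_{\beta,c}(j)>\alpha\}\in F_c\quad\text{for every }\alpha<\beta.
\end{equation}
Now let $i=(j,p,x)\in I$, and put $\zeta:=e_{\beta,c}(p)$. If $x\in\dom(q_\zeta)$ and $q_\zeta(x)=(\alpha,s)$ with $\alpha<\beta$, let
\begin{equation}\label{w}
w^i_{\beta,c}:=(t^i_\beta\oplus t^i_\alpha\oplus s)\cap[\eta_{\beta,c}(j),\alpha).
\end{equation}
In any other case, let $w^i_{\beta,c}:=\emptyset$. These sets are finite by (i), and (iv) follows from \eqref{high}.

It remains to check (v), whether or not $\beta\in S$. The arrays $u_{\beta,c}$ and $u^-_{\beta,c}$ are equal, unless $\beta\in S$ has color $c$, in which case they are $w_{\beta,c}$ and $\mathbf 0$, respectively. So by (iv), $u_{\beta,c}\cap\alpha=_cu^-_{\beta,c}\cap\alpha$ for all $\alpha<\beta$. Now (v) follows from \eqref{z} and \eqref{goal}. The recursion is complete.

\smallskip
\underline{One of the trees is Souslin.} By (i), for every $i\in I$ we have a uniformly coherent tree $T^i:=T(\langle t^i_\beta\mid\beta<\kappa\rangle)$. Towards a contradiction, suppose that every $T^i$ has an antichain $A^i$ of size $\kappa$.

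Call a node of $T^i$ \emph{rich} if $\kappa$ many members of $A^i$ lie above it. A node below a rich node is rich. Since the levels have size $\le\lambda$, every level contains a rich node.

\begin{claim}\label{roots} There is a $\s$-increasing sequence $\langle R_\chi\mid\chi<\lambda\rangle$ of members of $[\kappa]^{\le\mu}$ such that for every $\chi<\lambda$, the following set is cofinal in $\kappa$:
$$\Delta_\chi:=\{\delta<\kappa\mid\forall i\in J\times\mu\times\chi\ \exists r\in[R_\chi\cap\delta]^{<\omega}\ ((\delta,t^i_\delta\oplus r)\text{ is rich})\}.$$
\end{claim}
\begin{proof} Fix $\chi<\lambda$. For $\delta\in E^\kappa_\lambda$ and $i\in J\times\mu\times\chi$, pick a finite $r\s\delta$ such that $(\delta,t^i_\delta\oplus r)$ is rich. For a fixed $\delta$, the union of these sets has size $\le\mu$. So it is included in $D_\xi(\beta)$ for some $\beta<\delta$ and $\xi<\lambda$. By Fodor's lemma, a single set $R'_\chi:=D_\xi(\beta)$ works for stationarily many $\delta$. Finally, put $R_\chi:=\bigcup_{\chi'\le\chi}R'_{\chi'}$.
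\end{proof}

For all $\eta<\kappa$ and $i\in I$, pick a finite $r^i_\eta\s\eta$ such that $(\eta,t^i_\eta\oplus r^i_\eta)$ is rich. If it can be picked inside one of the sets $R_\chi$, then do so with $\chi$ as small as possible. Next, pick a member of $A^i$ strictly above this node, and write it as
$$y^i_\eta=(\alpha^i_\eta,\ t^i_{\alpha^i_\eta}\oplus s^i_\eta),$$
where $s^i_\eta$ is a finite subset of $\alpha^i_\eta$. For $(j,p)\in J\times\mu$, define $h_{\eta,j,p}:\lambda\to N$ by
$$h_{\eta,j,p}(x):=(\alpha_\eta^{(j,p,x)},s_\eta^{(j,p,x)}).$$
Pick $\zeta(\eta)<\kappa$ such that $q_{\zeta(\eta)}$ meets $h_{\eta,j,p}$ for all $(j,p)\in J\times\mu$. Since $|I|=\lambda$, the following set is a club:
$$E:=\{\gamma<\kappa\mid\forall\eta<\gamma\ \forall i\in I\ (\zeta(\eta)<\gamma\text{ and }\alpha^i_\eta<\gamma)\}.$$
For each $\gamma\in S\cap E$, choose, in this order:
\begin{itemize}
\item $\chi(\gamma)<\lambda$ that includes $\dom(q_{\zeta(\gamma[n])})$ for all $n<\omega$;
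\item $\delta(\gamma)\in\Delta_{\chi(\gamma)}$ above $\gamma$;
\item a color $c=c(\gamma)$ of $\gamma$, with $\xi_c$ so large that $\gamma\in D_{\xi_c}(\delta(\gamma))$, and that $\gamma[n]$ and $\zeta(\gamma[n])$ belong to $D_{\xi_c}(\gamma)$ for all $n<\omega$.
\end{itemize}
There are $\chi,c<\lambda$ such that $\chi(\gamma)=\chi$ and $c(\gamma)=c$ for $\kappa$ many $\gamma\in S\cap E$. Among these, pick a set $\Gamma$ of order-type $\lambda$ such that $\sup(\Gamma\cap\gamma)<\gamma$ for all $\gamma\in\Gamma$. Pick $\beta<\kappa$ above $\Gamma$, and put
$$b:=t_\beta\oplus u_{\beta,c}.$$

\begin{claim}\label{hit} For every $\gamma\in\Gamma$, there are $i\in J\times\mu\times\chi$, a finite $r\s R_\chi\cap\beta$, and an ordinal $\alpha$ with $\sup(\Gamma\cap\gamma)<\alpha<\gamma$, such that
$$(\alpha,(b^i\oplus r)\cap\alpha)\in A^i.$$
\end{claim}
\begin{proof} Put $\delta:=\delta(\gamma)$. As $\gamma\in S$ has color $c$, we have $u_{\gamma,c}=w_{\gamma,c}$. As $D_{\xi_c}(\gamma)$ includes the ladder of $\gamma$, the functions $e_{\gamma,c}$ and $\eta_{\gamma,c}$ were defined. By (v), (iii) and \eqref{high}, each of the following holds for $F_c$-almost all $j$:
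\begin{enumerate}
\item[(a)] $b^i\cap\gamma=t^i_\gamma\oplus w^i_{\gamma,c}$ for all $i\in I_j$;
\item[(b)] $t^i_\delta\cap\gamma=t^i_\gamma$ for all $i\in I_j$;
\item[(c)] $\eta_{\gamma,c}(j)>\sup(\Gamma\cap\gamma)$.
\end{enumerate}
Fix $j$ satisfying all three, and put $\eta:=\eta_{\gamma,c}(j)$. Since $\eta$ lies on the ladder of $\gamma$, we have $\zeta(\eta)\in D_{\xi_c}(\gamma)$. So we may pick $p<\mu$ with $e_{\gamma,c}(p)=\zeta(\eta)$. By the choice of $\zeta(\eta)$, we may then pick $x\in\dom(q_{\zeta(\eta)})\s\chi$ with $q_{\zeta(\eta)}(x)=h_{\eta,j,p}(x)$. Put
$$i:=(j,p,x),\quad r:=r^i_\eta,\quad\alpha:=\alpha^i_\eta,\quad s:=s^i_\eta.$$
Thus $q_{\zeta(\eta)}(x)=(\alpha,s)$. By (c) and $\gamma\in E$, we have $\sup(\Gamma\cap\gamma)<\eta<\alpha<\gamma$.

Let us see that $r\s R_\chi$. As $\delta\in\Delta_\chi$, there is a finite $r'\s R_\chi\cap\delta$ such that $(\delta,t^i_\delta\oplus r')$ is rich. By (b) and \eqref{eta}, $t^i_\delta\cap\eta=t^i_\eta$. So $(\eta,t^i_\eta\oplus(r'\cap\eta))$ is rich, and the minimality in the choice of $r^i_\eta$ gives $r\s R_\chi$.

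Finally, we check that $(b^i\oplus r)\cap\alpha=t^i_\alpha\oplus s$, so that the node in question is $y^i_\eta$. By \eqref{w},
$$w^i_{\gamma,c}=(t^i_\gamma\oplus t^i_\alpha\oplus s)\cap[\eta,\alpha).$$

$\br$ Below $\eta$, (a) and \eqref{eta} give $(b^i\oplus r)\cap\eta=t^i_\eta\oplus r$. This equals $(t^i_\alpha\oplus s)\cap\eta$, because $y^i_\eta$ lies above $(\eta,t^i_\eta\oplus r)$.

$\br$ On $[\eta,\alpha)$, the set $r$ has no elements, and by (a), $b^i$ agrees there with $t^i_\gamma\oplus(t^i_\gamma\oplus t^i_\alpha\oplus s)=t^i_\alpha\oplus s$.
\end{proof}

There are at most $\mu$ many pairs $(i,r)$ as in Claim \ref{hit}, whereas $|\Gamma|=\mu^+$. So two distinct elements of $\Gamma$ yield the same pair $(i,r)$. They provide two members of $A^i$ of different heights, and both lie below the node $(\beta,b^i\oplus r)$ of $T^i$. This contradicts the fact that $A^i$ is an antichain.

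It follows that $T^i$ is $\kappa$-Souslin for some $i\in I$.
\end{proof}

\section{Putting the pieces together}\label{sec5}

Theorem D is Theorem \ref{main}. We now derive the other results.

\begin{proof}[Proof of Theorem C] If $2^\mu\le\mu^{++}$, then $\meet(\mu)\le\mu^{++}$ by Proposition \ref{easy}(1). If $\mu$ is regular and $\mathfrak b_{\mu^+}=\mu^{++}$, then the same inequality holds by Proposition \ref{bound}. In both cases, Theorem D applies.

If $\mu^{<\mu}=\mu$, then adding a Cohen subset of $\mu$ preserves cardinals, and hence preserves $\square_{\mu^+}$. By Proposition \ref{cohen}, Theorem D applies in the extension.
\end{proof}

\begin{proof}[Proof of Theorem A] This is the last assertion of Theorem C, with $\mu=\aleph_0$.
\end{proof}

\begin{proof}[Proof of Theorem B] By Propositions \ref{easy} and \ref{bound}, each of the hypotheses implies that $\meet(\aleph_0)\le\aleph_2$. Now appeal to Theorem D.
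\end{proof}

\begin{proof}[Proof of Corollary \ref{mahlo}] By Section \ref{sec2}, $\meet(\aleph_0)\le\aleph_2$ in each of the three cases. So by Theorem D, $\square_{\aleph_1}$ fails, and hence $\aleph_2$ is Mahlo in $L$.
\end{proof}

\section{Remarks and Open Problems}\label{sec6}
\subsection*{Remarks}

\begin{remark} Square cannot be omitted from Theorem B. Relative to a weakly compact cardinal, the nonexistence of $\aleph_2$-Souslin trees is consistent with $2^{\aleph_0}=\aleph_1$ \cite{laversh}, and also with $2^{\aleph_0}=\aleph_2$ \cite{mitchell}.
\end{remark}

\begin{remark} The proof has only $\mu^+$ many colors, yet it accommodates $\mu^{++}$ many candidates. The reason is that a color does not name a candidate. It only tells each $\gamma\in S$ how far to look into its own enumeration of the candidates below $\gamma$. Different members of $\Gamma$ may succeed by means of different candidates, and in different trees. This is what allows $2^\mu=\mu^{++}$, and it is also why agreement at a single point suffices in the definition of $\meet(\mu)$.
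\end{remark}

\subsection*{Open Problems}

The argument uses in an essential way that $\lambda$ is a successor cardinal: the filters of Lemma \ref{filters} live on a set of size less than $\lambda$. In particular, we have not removed the cardinal arithmetic from the theorem of \cite{ost} on successors of singular cardinals.

\begin{q} Suppose that $\theta$ is a singular strong limit cardinal, or a weakly compact cardinal. Does $\square_\theta$ entail the existence of a $\theta^+$-Souslin tree when $2^\theta>\theta^+$?
\end{q}

The bound on order-types in a $\square_\lambda$-sequence is what keeps the sets $D_\xi(\beta)$ small. So our method does not reach the original form of the following question.

\begin{q}[Rinot \cite{jkappa}] Does $\square(\aleph_2)$ imply that there is an $\aleph_2$-Souslin tree in the extension by a single Cohen real?
\end{q}

\begin{thebibliography}{99}
\bibitem{engelking} R. Engelking, \emph{General Topology}, 2nd ed., Heldermann, Berlin, 1989.
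\bibitem{gregory} J. Gregory, Higher Souslin trees and the generalized continuum hypothesis, \emph{J. Symbolic Logic} 41 (1976).
\bibitem{irrgang} B. Irrgang, Forcings constructed along morasses, \emph{J. Symbolic Logic} 76 (2011), 1097--1125.
\bibitem{jensen} R. B. Jensen, The fine structure of the constructible hierarchy, \emph{Ann. Math. Logic} 4 (1972).
\bibitem{lhr} C. Lambie-Hanson and A. Rinot, A forcing axiom deciding the generalized Souslin Hypothesis, \emph{Canad. J. Math.} 71 (2019); arXiv:1708.06932.
\bibitem{laversh} R. Laver and S. Shelah, The $\aleph_2$-Souslin hypothesis, \emph{Trans. Amer. Math. Soc.} 264 (1981).
\bibitem{mitchell} W. Mitchell, Aronszajn trees and the independence of the transfer property, \emph{Ann. Math. Logic} 5 (1972).
\bibitem{moore} J. T. Moore, A solution to the $L$ space problem, \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem{ost} A. Rinot, The Ostaszewski square, and homogeneous Souslin trees, \emph{Israel J. Math.} 199 (2014); arXiv:1105.2944.
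\bibitem{revisited} A. Rinot, Higher Souslin trees and the GCH, revisited, \emph{Adv. Math.} 311 (2017).
\bibitem{jkappa} A. Rinot, On the ideal $J[\kappa]$, \emph{Ann. Pure Appl. Logic} 173 (2022); arXiv:2104.09151.
\bibitem{rt} A. Rinot and S. Todor\v{c}evi\'c, Rectangular square-bracket operation for successor of regular cardinals, \emph{Fund. Math.} 220 (2013).
\bibitem{solovay} S. Shelah, Can you take Solovay's inaccessible away?, \emph{Israel J. Math.} 48 (1984).
\bibitem{diamonds} S. Shelah, Diamonds, \emph{Proc. Amer. Math. Soc.} 138 (2010).
\bibitem{shst} S. Shelah and L. Stanley, $S$-forcing. I. A ``black-box'' theorem for morasses, with applications to super-Souslin trees, \emph{Israel J. Math.} 43 (1982).
\bibitem{walks} S. Todor\v{c}evi\'c, \emph{Walks on Ordinals and Their Characteristics}, Progress in Mathematics 263, Birkh\"auser, 2007.
\bibitem{velickovic} B. Veli\v{c}kovi\'c, Jensen's $\square$ principles and the Nov\'ak number of partially ordered sets, \emph{J. Symbolic Logic} 51 (1986).
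\end{thebibliography}

\end{document}
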